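\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\step}[1]{\par\medskip\noindent\textit{#1.}\enspace\ignorespaces}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rest}{\mathbin{\llcorner}}
\DeclareMathOperator{\dv}{div}
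\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator*{\esssup}{ess\,sup}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Mean curvature flow with transport noise]{Mean curvature flow with transport noise: existence and partial regularity in arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study motion by mean curvature in the flat torus, in any dimension and codimension, perturbed by Stratonovich transport noise that is white in time and smooth in space. Starting from an arbitrary integral cycle, we construct a global martingale solution in the sense of Brakke by a Trotter--Kato splitting with adapted step size. For every solution in this sense we prove that, almost surely, Huisken's monotonicity formula holds up to a H\"older error at all points of space-time simultaneously. From this we deduce Brakke's regularity theorem: the flow is a classical solution on an open dense subset of its support, which contains all points of Gaussian density one. We also prove weak-strong uniqueness.
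\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Setting}
Let $1\le m<d$ and $\TT^d=\R^d/\Z^d$. We are interested in $m$-dimensional surfaces $M_t\subset\TT^d$ whose points move according to
\begin{equation}\label{smcf}
\d x = H\,\d t+\sum_{k\in\N}\xi_k(x)\circ\d\beta^k .
\end{equation}
Here $H$ is the mean curvature vector of $M_t$, the $\beta^k$ are independent standard Wiener processes, and the vector fields $\xi_k\colon\TT^d\to\R^d$ satisfy
\begin{equation}\label{cond_xi}
\sum_{k}\|\xi_k\|_{C^\ell}^2<\infty\quad\text{for every }\ell\in\N .
\end{equation}
They need not be small, divergence-free, or commuting.

Without the curvature term, \eqref{smcf} generates a stochastic flow $(\Phi_t)_{t\ge0}$ of smooth diffeomorphisms. Almost surely, $\Phi_t$ and $\Phi_t^{-1}$ are locally H\"older continuous in $t$ with every exponent below $\frac12$, with values in every $C^\ell$ (cf.~\cite[Chapter~4]{Kunita}). We put $\Phi_{s,t}:=\Phi_t\circ\Phi_s^{-1}$ for all $s,t\ge0$. A family of embedded submanifolds $M_t$ is a \emph{classical solution} of \eqref{smcf} if $\Phi_t^{-1}(M_t)$ moves by mean curvature for the pull-back $g_t$ of the Euclidean metric under $\Phi_t$, and has local parametrizations $F_t$ for which all spatial derivatives of $F$ and $\partial_tF$ are continuous.

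Classical solutions develop singularities. For the deterministic flow, the theory beyond singularities in general codimension rests on the existence of varifold solutions \cite{Brakke,Ilmanen94}, on Huisken's monotonicity formula \cite{Huisken,Ilmanen95}, and on Brakke's regularity theorem \cite{Brakke}. We prove all three for \eqref{smcf} (cf.~Theorems~\ref{th:existence}, \ref{th:monotonicity}, and \ref{th:regularity} below).

\subsection{White noise versus deterministic forcing}
Stochastic mean curvature flow goes back to Kawasaki and Ohta \cite{KO}. For hypersurfaces, Yip \cite{Yip} approximated \eqref{smcf} by alternating a minimizing movement with the flow $\Phi$, and R\"oger and Weber \cite{RW} approximated it by a stochastic Allen--Cahn equation. Both works prove tightness. As observed in \cite[\S1]{HRR}, neither identifies an evolution law for the limit, although a formal passage to the limit in the localized energy balance is discussed in the last section of \cite{RW}. For related noises there are results on level-set solutions \cite{LS,DLN,SY}, on graphs \cite{ER,HRR,DHR}, and on smooth solutions for short times \cite{Yokoyama,XZ}; see also the recent preprint \cite{WZ}. Hofmanov\'a, R\"oger, and von Renesse \cite[\S1]{HRR} point out, for their model, that it is unclear how to control the additional It\^o terms in Huisken's formula. To our knowledge, no global existence theorem for varifold solutions in higher codimension, no monotonicity formula, and no regularity theorem for varifold solutions has been available for a space-dependent noise that is white in time.

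If the noise is replaced by a deterministic velocity field $u$, much more is known. Takasao and Tonegawa \cite{TT} construct Brakke flows of hypersurfaces when $u$ has Sobolev regularity. Kasai and Tonegawa \cite{KT} prove Brakke's regularity theorem for $u$ in subcritical Lebesgue spaces, Tonegawa \cite{Tonegawa} obtains second derivatives for H\"older continuous $u$, and De Philippis, Gasparetto, and Schulze \cite{DGS} give a short proof for bounded $u$. These results need $u$ to be at least square-integrable in time, whereas the velocity in \eqref{smcf} is only a distribution in time. Passing to $\Phi_t^{-1}(M_t)$ does not remove the difficulty. The area balance then contains $\partial_tg_t$, paired with the tangent planes of the surface, and $g_t$ is as rough in time as a Wiener process.

\subsection{Weak formulation and main results}
Let $\cM$ be the space of finite nonnegative Borel measures on $\TT^d$ with the weak topology, and write $|\mu|:=\mu(\TT^d)$. Let $G$ be the Grassmannian of $m$-planes $S\subset\R^d$. An integer $m$-rectifiable $\mu\in\cM$ defines the varifold $V_\mu(f):=\int f(x,T_x\mu)\,\d\mu$ on $\TT^d\times G$. If, in addition, there is $H\in L^2(\mu;\R^d)$ with
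\begin{equation}\label{first_var}
V_\mu(\dv_SY)=-\int H\cdot Y\,\d\mu\quad\text{for all }Y\in C^1(\TT^d;\R^d),
\end{equation}
we set
\[
\cW(\mu):=\int|H|^2\,\d\mu,\qquad \cB(\mu,\phi):=\int\bigl(-\phi|H|^2+H\cdot\nabla\phi\bigr)\,\d\mu .
\]
For all other $\mu\in\cM$ we set $\cW(\mu):=\infty$ and $\cB(\mu,\phi):=0$.

The deterministic flow of $\xi_k$ moves points and planes, and so defines a vector field $\hat\xi_k$ on $\TT^d\times G$. For functions $f(x,S)$ let
\begin{equation}\label{def_L}
L_kf:=\hat\xi_kf+q_kf,\qquad q_k(x,S):=\dv_S\xi_k(x),\qquad A:=\frac12\sum_kL_k^2 .
\end{equation}
In particular $L_k\phi=\xi_k\cdot\nabla\phi+q_k\phi$ if $\phi$ depends on $x$ only. For a smooth evolution according to \eqref{smcf} and $\mu_t=\cH^m\rest M_t$, It\^o's formula shows that the process \eqref{brakke} below is constant. Following Brakke, we allow it to decrease.

\begin{definition}\label{def:solution}
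A stochastic Brakke flow consists of a filtered probability space satisfying the usual conditions, independent $(\cF_t)$-Wiener processes $\beta^k$, and an adapted c\`adl\`ag process $(\mu_t)_{t\ge0}$ in $\cM$ with the following two properties. First,
\begin{equation}\label{moments}
\EE\sup_{t\le T}|\mu_t|^p+\EE\Bigl(\int_0^T\cW(\mu_t)\,\d t\Bigr)^p<\infty\quad\text{for all }p,T\in[1,\infty).
\end{equation}
Second, for every nonnegative $\phi\in C^\infty(\TT^d)$ the process
\begin{equation}\label{brakke}
t\mapsto\mu_t(\phi)-\int_0^t\bigl(\cB(\mu_s,\phi)+V_s(A\phi)\bigr)\,\d s-\sum_k\int_0^tV_s(L_k\phi)\,\d\beta^k_s
\end{equation}
is almost surely nonincreasing. Here $V_s:=V_{\mu_s}$ if $\cW(\mu_s)<\infty$, and $V_s:=0$ otherwise.
\end{definition}

An inequality of this kind permits the surface to vanish at once. As in \cite{Ilmanen94}, we rule this out by constructing a continuous family of cycles below the flow.

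\begin{theorem}[global martingale solutions]\label{th:existence}
Let $\Sigma_0$ be an integral $m$-cycle in $\TT^d$. Then there exist a stochastic Brakke flow $\mu$ and an adapted, weakly continuous process $(\Sigma_t)_{t\ge0}$ of integral cycles starting at $\Sigma_0$ such that, almost surely,
\begin{equation}\label{enhanced}
\mu_0=\|\Sigma_0\|\qquad\text{and}\qquad\|\Sigma_t\|\le\mu_t\quad\text{for all }t\ge0 .
\end{equation}
\end{theorem}

The next two theorems hold for every stochastic Brakke flow, however it was constructed. We lift $\mu_t$ and $\Phi_t$ to $\R^d$. Let $\Gamma$ be the support of $\mu_t\,\d t$ in $\R^d\times(0,\infty)$, with time slices $\Gamma_t$. For $\bx=(x,s)$ and $t<s$ define
\[
\Theta(\bx,t):=\int_{\R^d}\rho\bigl(x'-\Phi_{s,t}(x),s-t\bigr)\,\d\mu_t(x'),\qquad \rho(w,\sigma):=(4\pi\sigma)^{-\frac m2}e^{-\frac{|w|^2}{4\sigma}} .
\]

\begin{theorem}[monotonicity formula]\label{th:monotonicity}
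For a stochastic Brakke flow the following holds almost surely. For all $\gamma\in(0,1)$ and $0<t_0<T$ there is $K<\infty$ such that
\begin{equation}\label{monotonicity}
\Theta(\bx,t_2)+\int_{t_1}^{t_2}\!\!\int\Bigl|H+\frac{S^\perp w}{2(s-t)}\Bigr|^2\rho(w,s-t)\,\d V_t(x',S)\,\d t\le\Theta(\bx,t_1)+K(s-t_1)^{\frac\gamma2}
\end{equation}
for all $\bx=(x,s)$ and $t_0\le t_1\le t_2<s\le\min\{T,t_1+1\}$, where $w=x'-\Phi_{s,t}(x)$. The Gaussian density $\Theta(\bx):=\lim_{t\nearrow s}\Theta(\bx,t)$ exists on all of $\R^d\times(0,\infty)$ and is upper semicontinuous. It is at least $1$ on $\Gamma$ and zero elsewhere. For almost every $s$, it agrees $\mu_s$-almost everywhere with the multiplicity of $\mu_s$.
\end{theorem}

\begin{theorem}[partial regularity]\label{th:regularity}
For a stochastic Brakke flow, let $\cR$ be the set of points of $\Gamma$ at which $\Theta|_\Gamma$ has a local minimum. Then, almost surely:
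\begin{enumerate}
\item\label{it:dense} $\cR$ is relatively open and dense in $\Gamma$.
\item\label{it:unit} $\cR$ contains every point with $\Theta=1$. In particular, for almost every $s$ it contains $(x,s)$ for $\mu_s$-almost every $x$ of multiplicity one.
\item\label{it:smooth} For every $(x,s)\in\cR$ there are an open ball $B\ni x$ and $s_1<s$ such that $(\Gamma_t\cap B)_{s_1<t\le s}$ is a classical solution of \eqref{smcf}.
\end{enumerate}
\end{theorem}

\begin{theorem}[weak-strong uniqueness]\label{th:uniqueness}
Let $\Sigma_0$ be given by a smooth closed oriented submanifold $M_0$ with multiplicity one, and let $(\mu,\Sigma)$ be any pair with the properties in Theorem~\ref{th:existence}. Almost surely, if $(M_t)_{0\le t\le t_*}$ is a classical solution of \eqref{smcf} that starts at $M_0$ and consists of closed submanifolds, then $\mu_t=\cH^m\rest M_t$ for all $t<t_*$.
\end{theorem}

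\begin{remark}
The periods $\Sigma_t(\d x_{i_1}\wedge\dots\wedge\d x_{i_m})$ are integers and continuous in $t$, so the homology class of $\Sigma_t$ is constant. If it is nonzero, the flow of Theorem~\ref{th:existence} never vanishes. The time interval in Theorem~\ref{th:regularity}~\eqref{it:smooth} has to be one-sided, because Definition~\ref{def:solution} allows sudden loss of mass.
\end{remark}

\subsection{Decomposition of the dynamics}\label{sec:scheme}
We borrow the strategy by which Gess and Gnann \cite{GG} solve the stochastic thin-film equation. They alternate weak solutions of the deterministic equation, taken from the existing theory, with the Stratonovich transport equation. The first step dissipates energy. The second loses no derivatives and increases the expected energy only at a bounded rate, so the estimates can be summed over the steps. For \eqref{smcf} the energy is the area, and the deterministic solutions are those of Ilmanen \cite{Ilmanen94}. The use of $\Phi$ as the stochastic step is already present in \cite{Yip}.

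The set of integral cycles is separable for the metric
\[
\mathsf d(\Sigma,\Sigma'):=\sup_{\|\omega\|_{C^1}\le1}|\Sigma(\omega)-\Sigma'(\omega)|+\sup_{\|\phi\|_{C^1}\le1}\bigl|\|\Sigma\|(\phi)-\|\Sigma'\|(\phi)\bigr|,
\]
since sets of bounded mass are totally bounded. Fix an enumerated countable dense subset $\cC\ni\Sigma_0$ and $\delta\in(0,1)$. Starting from $\Sigma^0:=\Sigma_0$ at time $t_0:=0$, we iterate the following steps.
\begin{enumerate}
\item[(D)] \emph{Deterministic dynamics}: Run Ilmanen's flow $\nu^j$ from $\Sigma^j\in\cC$ up to a time $\tau_j\le\delta$ that depends on $\Sigma^j$ and is selected in Corollary~\ref{cor:step}. This gives a cycle $\Sigma^{j+1/2}$. Set $t_{j+1}:=t_j+\tau_j$.
\item[(S)] \emph{Stochastic dynamics}: Transport this cycle for the same length of time, that is, form $(\Phi_{t_j,t})_\#\Sigma^{j+1/2}$ for $t\in[t_j,t_{j+1}]$.
\item[(DS)] \emph{Restart}: Let $\Sigma^{j+1}$ be the first element of $\cC$ within $\mathsf d$-distance $2^{-j-1}\delta$ of $(\Phi_{t_j,t_{j+1}})_\#\Sigma^{j+1/2}$.
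\end{enumerate}
The choices in (D) are made once for each element of $\cC$. Hence $\Sigma^j$, $\nu^j$, $\tau_j$, and $\Sigma^{j+1/2}$ take countably many values and are $\cF_{t_j}$-measurable, and the $t_j$ are stopping times. No measurable selection of Brakke flows is needed.

Two difficulties have no counterpart in \cite{GG}. First, the noise acts on the tangent planes at the end of each deterministic step, while curvature is controlled only on average in time. This is why $\tau_j$ must be selected. Second, Ilmanen's bound $\sqrt{\tau_j}\,\bM(\Sigma^j)$ on the displacement of the cycle cannot be summed over the steps. We replace it by a bound that involves the mass lost.

The regularity theory uses the same property of transport noise at small scales. Seen from a trajectory of $\Phi$, the noise changes density ratios at scale $r$ during a time $r^2$ by a relative amount of order $r$. The center $\Phi_{s,t}(x)$ in \eqref{monotonicity} anticipates the future, so It\^o's formula does not apply to it. We therefore treat all adapted trajectories $\Phi_t(y)$ at once by a chaining argument, and obtain the required density bounds by induction on the scale.

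\subsection{Outline}
The two steps of the scheme are analyzed in \S\ref{sec:det} and \S\ref{sec:sto}. Uniform estimates follow in \S\ref{sec:bounds}, and Theorem~\ref{th:existence} is proved in \S\ref{sec:convergence}. In \S\ref{sec:mono} we derive a pathwise Brakke inequality, Theorem~\ref{th:monotonicity}, and the existence of self-similar tangent flows. Theorems~\ref{th:regularity} and~\ref{th:uniqueness} are proved in \S\ref{sec:regularity}, and \S\ref{sec:conclusion} lists open questions. Facts on varifolds are collected in Appendix~\ref{app:varifolds}, and a product rule is given in Appendix~\ref{app:product}.

\subsection{Notation and conventions}
\subsubsection*{Planes}
A plane $S\in G$ is identified with the orthogonal projection onto it. We write $S^\perp=I-S$ and $\dv_SY=\operatorname{tr}(S\,DY)$.

\subsubsection*{Currents}
A cycle is an integral $m$-current $\Sigma$ without boundary. Its weight measure is $\|\Sigma\|$, its mass is $\bM(\Sigma)$, and $\omega$ stands for a smooth $m$-form. By the Federer--Fleming theorem, the cycles of mass at most $R$ form a weakly compact set. We refer to \cite{Simon} for currents and varifolds.

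\subsubsection*{Constants}
The constant $C$ may change from line to line and may always depend on $d$ and the $\xi_k$. It never depends on $\delta$.

\section{Deterministic dynamics}\label{sec:det}
By a Brakke flow we mean a family $(\nu_t)_{t\ge0}$ in $\cM$ such that $\cW(\nu_t)$ is locally integrable and
\begin{equation}\label{brakke_det}
\nu_t(\phi)-\nu_s(\phi)\le\int_s^t\cB(\nu_{t'},\phi)\,\d t'\quad\text{for all }0\le s\le t\text{ and }0\le\phi\in C^2(\TT^d).
\end{equation}
On $\TT^d\times\R$ let $z$ be the last coordinate, $e$ its unit vector, and $\pi$ the projection onto $\TT^d$. Along a rectifiable set we split $e=e^\top+e^\perp$ into its tangential and normal parts. The following statement is contained in \cite[\S\S2, 3, 8]{Ilmanen94}; see also the summary in \cite[\S2]{Schulze}.

\begin{theorem}[Ilmanen \cite{Ilmanen94}]\label{th:ilmanen}
Let $\Sigma$ be a cycle of mass $M$. There exist a Brakke flow $\nu$ with $\nu_0=\|\Sigma\|$ and, along a sequence $\eps\searrow0$, locally integral $(m+1)$-currents $P^\eps$ supported in $\{z\ge0\}$, such that:
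\begin{enumerate}
\item\label{il1} $\partial P^\eps=\Sigma\times\{0\}$ and $\eps^{-1}\int\exp(-z/\eps)\,\d\|P^\eps\|\le M$.
\item\label{il2} In $\{z>0\}$, the varifold of $P^\eps$ has mean curvature $-e^\perp/\eps$.
\item\label{il3} For almost every $t>0$, the translates of $\|P^\eps\|$ by $-te/\eps$ converge to $\nu_t\otimes\d z$ as Radon measures.
\end{enumerate}
\end{theorem}

The estimate \eqref{step_b} below sharpens the continuity estimate of \cite[\S5]{Ilmanen94} and is obtained from the same first variation identity.

\begin{corollary}[quantitative estimates]\label{cor:step}
Let $\delta\in(0,1)$, and let $\Sigma$, $M$, and $\nu$ be as in Theorem~\ref{th:ilmanen}. There are $\tau\in[\delta^2/(1+M),\delta]$ and a cycle $\Sigma'$ with $\|\Sigma'\|\le\nu_\tau$ such that, with $\kappa:=M-\bM(\Sigma')$,
\begin{subequations}
\begin{gather}
\int_0^\tau\cW(\nu_t)\,\d t\le\kappa,\qquad\tau\,\cW(\nu_\tau)\le3(\tau+\kappa),\label{step_a}\\
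|\Sigma'(\omega)-\Sigma(\omega)|\le\|\d\omega\|_\infty\sqrt{\tau M\kappa},\label{step_b}\\
|V_{\nu_\tau}(f)-V_{\|\Sigma'\|}(f)|\le\|f\|_\infty\,\kappa,\label{step_c}\\
\Var_{t\in[0,\tau]}\nu_t(\phi)\le C\|\phi\|_{C^2}(\tau M+\kappa)\label{step_d}
\end{gather}
\end{subequations}
for all $\omega$, all $f\in C(\TT^d\times G)$, and all $0\le\phi\in C^2(\TT^d)$. Here $\Var$ denotes total variation.
\end{corollary}

\begin{proof}[Proof of Corollary~\ref{cor:step}]
Let $\alpha$ and $\lambda$ be the images under $z$ of $|e^\top|^2\|P^\eps\|$ and $\eps^{-1}|e^\perp|^2\|P^\eps\|$. Then $z_\#\|P^\eps\|=\alpha+\eps\lambda$, and $\alpha(\{0\})=0$ because $e^\top=0$ almost everywhere on $\{z=0\}$. Testing property \eqref{il2} with $\zeta(z)e$ gives $\int\zeta'\,\d\alpha=\int\zeta\,\d\lambda$ for $\zeta\in C_c^\infty(0,\infty)$. Hence $\alpha$ has a density $a(b)=c-\lambda([0,b])\ge0$ with a constant $c$. By Fubini's theorem, the weighted mass in property \eqref{il1} equals $c$. Thus
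\begin{equation}\label{slab}
a(b)+\lambda([0,b])\le M,\qquad\|P^\eps\|(\{z\in J\})\le M(|J|+\eps)\quad\text{for intervals }J.
\end{equation}
The Jacobian of $\pi$ on $P^\eps$ is $|e^\perp|$, so the Cauchy--Schwarz inequality yields
\begin{equation}\label{sweep}
\bM\bigl(\pi_\#(P^\eps\rest\{z\in J\})\bigr)^2\le\eps\,\lambda(J)\,M(|J|+\eps).
\end{equation}

\step{Construction of cycles}
Fix $t$ as in property \eqref{il3} and put $b_\eps:=t/\eps$. Since $a$ is nonincreasing,
\[
a(b_\eps)\ge\|P^\eps\|(\{b_\eps<z<b_\eps+1\})-\eps M\to|\nu_t| ,
\]
and therefore $\limsup_\eps\lambda([0,b_\eps])\le M-|\nu_t|$. For almost every $b$, the projected slice
\[
\Sigma^\eps_b:=\Sigma-\partial\pi_\#(P^\eps\rest\{z\le b\})
\]
is a cycle. By \eqref{sweep}, the cycles with $b\in(b_\eps-1,b_\eps)$ are within flat distance $O(\sqrt\eps)$ of each other. By \eqref{slab} and slicing, one of them has mass at most $M(1+\eps)$. Along a subsequence they therefore converge, uniformly in $b$, to one cycle $\Sigma'_t$. Averaging over $b$ and using property \eqref{il3}, we find $\|\Sigma'_t\|\le\nu_t$. Applying \eqref{sweep} with $J=[0,b]$, we find
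\begin{equation}\label{displacement}
|\Sigma'_t(\omega)-\Sigma(\omega)|^2\le\|\d\omega\|_\infty^2\,tM(M-|\nu_t|).
\end{equation}

\step{Choice of $\tau$}
Let $F(t):=t+\int_0^t\cW(\nu_s)\,\d s$ and $\tau_*:=\delta^2/(1+M)$. By \eqref{brakke_det} with $\phi=1$, we have $F(t)\le t+M-|\nu_t|$. If $tF'(t)>3F(t)$ held almost everywhere on $[\tau_*,\delta]$, we would get
\[
F(\delta)\ge(\delta/\tau_*)^3\,\tau_*=(1+M)^2/\delta>1+M,
\]
which is false. So we can choose $\tau\in[\tau_*,\delta]$ such that $\Sigma':=\Sigma'_\tau$ is defined and $\tau\cW(\nu_\tau)\le3F(\tau)$.

\step{Proof of the estimates}
Since $M-|\nu_\tau|\le\kappa$, we obtain \eqref{step_a}, and \eqref{displacement} gives \eqref{step_b}. The rectifiable measures $\|\Sigma'\|\le\nu_\tau$ have the same tangent planes $\|\Sigma'\|$-almost everywhere. Hence $V_{\nu_\tau}-V_{\|\Sigma'\|}$ is a nonnegative measure of mass at most $\kappa$, which gives \eqref{step_c}. Finally, by \eqref{first_var} and \eqref{brakke_det}, both $\nu_t(\phi)$ and $\nu_t(\|\phi\|_\infty-\phi)$ become nonincreasing after subtracting $C\|\phi\|_{C^2}Mt$. Their sum $\|\phi\|_\infty|\nu_t|$ drops by at most $\|\phi\|_\infty\kappa$ on $[0,\tau]$, and \eqref{step_d} follows.
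\end{proof}

\section{Stochastic dynamics}\label{sec:sto}
The transport step is linear in the varifold and in the current. Let $\cL_k$ be the Lie derivative of forms along $\xi_k$.

\begin{proposition}\label{prop:transport}
Let $\Sigma$ be a cycle and $s\ge0$. For $t\ge s$ put $\hat\Sigma_t:=(\Phi_{s,t})_\#\Sigma$ and $U_t:=V_{\|\hat\Sigma_t\|}$. Then, for smooth $f$ and $\omega$,
\begin{subequations}\label{transport}
\begin{align}
\d U_t(f)&=U_t(Af)\,\d t+\sum_kU_t(L_kf)\,\d\beta^k,\label{transport_a}\\
\d\hat\Sigma_t(\omega)&=\frac12\sum_k\hat\Sigma_t(\cL_k^2\omega)\,\d t+\sum_k\hat\Sigma_t(\cL_k\omega)\,\d\beta^k.\label{transport_b}
\end{align}
\end{subequations}
The drift and the $\ell^2$-norm of the noise coefficients are bounded by $C\|f\|_{C^2}U_t(1)$ in \eqref{transport_a} and by $C\|\omega\|_{C^2}U_t(1)$ in \eqref{transport_b}.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:transport}]
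For fixed $(x,S)$, the pair $(x_t,S_t):=(\Phi_{s,t}(x),D\Phi_{s,t}(x)S)$ solves the Stratonovich equation driven by the fields $\hat\xi_k$. The Jacobian $J_t$ of $\Phi_{s,t}$ along $S$ solves $\d J_t=J_t\sum_kq_k(x_t,S_t)\circ\d\beta^k$. Hence
\[
\d\bigl(J_tf(x_t,S_t)\bigr)=\sum_kJ_t\,L_kf(x_t,S_t)\circ\d\beta^k=J_t\,Af(x_t,S_t)\,\d t+\sum_kJ_t\,L_kf(x_t,S_t)\,\d\beta^k .
\]
By the area formula, $U_t(f)=\int J_tf(x_t,S_t)\,\d U_s(x,S)$. The moments of $J_t$ are bounded uniformly in $(x,S)$, so the stochastic Fubini theorem gives \eqref{transport_a}. In the same way, \eqref{transport_b} follows from $\d(\Phi_{s,t}^*\omega)=\sum_k\Phi_{s,t}^*\cL_k\omega\circ\d\beta^k$. The bounds follow from \eqref{cond_xi}.
\end{proof}

No curvature appears in \eqref{transport}. This corresponds to the cancellation of highest derivatives in \cite[Lemma~A.3]{GG}, and it is why no smallness of the noise is needed.

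\section{Uniform bounds and time regularity of the approximations}\label{sec:bounds}
Let $\kappa_j:=\bM(\Sigma^j)-\bM(\Sigma^{j+1/2})$. For $t\in[t_j,t_{j+1})$ we put $\lfloor t\rfloor:=t_j$ and
\[
\mu^\delta_t:=\nu^j_{t-t_j},\qquad\bar\mu^\delta_t:=\nu^j_{\tau_j},\qquad\bar\Sigma^\delta_t:=\Sigma^{j+1/2},\qquad\hat\Sigma_t:=(\Phi_{t_j,t})_\#\Sigma^{j+1/2}.
\]
For $t\ge\sup_jt_j$ these four processes are set to zero. They are all adapted. Write $\bar V_t:=V_{\bar\mu^\delta_t}$ and $U_t:=V_{\|\hat\Sigma_t\|}$. Let $I_t(f)$ and $I'_t(\omega)$ be the integrals from $0$ to $t$ of the right-hand sides of \eqref{transport_a} and \eqref{transport_b}. As $(t_j,\Sigma^{j+1/2})$ takes countably many values, Proposition~\ref{prop:transport} applies on each interval $[t_j,t_{j+1})$.

\begin{proposition}\label{prop:bounds}
Almost surely $t_j\to\infty$. For every $T$ there are random variables $Z^\delta_T\ge1$ with $\sup_\delta\EE(Z^\delta_T)^p<\infty$ for all $p<\infty$, such that
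\begin{equation}\label{apriori}
\sum_{t_j\le T}\kappa_j+\sup_{t\le T}\bigl(|\mu^\delta_t|+|\bar\mu^\delta_t|+U_t(1)\bigr)+\int_0^T\bigl(\cW(\mu^\delta_t)+\cW(\bar\mu^\delta_t)\bigr)\,\d t\le Z^\delta_T .
\end{equation}
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:bounds}]
The errors made in (DS) add up to at most $\delta$. Summing the mass balances of all steps gives
\[
U_t(1)+\sum_{t_j\le t}\kappa_j\le y_t:=\bM(\Sigma_0)+1+I_t(1).
\]
By Proposition~\ref{prop:transport}, the drift and the noise coefficients of the continuous process $y$ are bounded by $Cy_t$. We stop $y$ at $t_n$ and upon reaching the level $n$, apply the Burkholder--Davis--Gundy and Gr\"onwall inequalities, and let $n\to\infty$. This bounds all moments of $y^*:=\sup_{t\le T}y_t$ uniformly in $\delta$. If $t_j\le T$, then $\bM(\Sigma^j)=U_{t_j}(1)+\kappa_j\le y^*$, so $\tau_j\ge\delta^2/(1+y^*)$. Hence $t_j\to\infty$. By \eqref{step_a}, estimate \eqref{apriori} holds with $Z^\delta_T:=C(y^*+T)$.
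\end{proof}

\begin{proposition}[regularity in time and consistency]\label{prop:time}
Fix $T$, a form $\omega$, and $0\le\phi\in C^\infty(\TT^d)$, and let $\delta\to0$ along a sequence.
\begin{enumerate}
\item\label{time1} The processes $\mu^\delta(\phi)$ are tight in $L^1(0,T)$, and $\EE\int_0^T|\mu^\delta_t(\phi)-\bar\mu^\delta_t(\phi)|\,\d t\to0$.
\item\label{time2} There are $K^\delta$, bounded in $L^1(\Omega)$, such that for $s,t\le T$
\[
|\bar\Sigma^\delta_t(\omega)-\bar\Sigma^\delta_s(\omega)|+|\bar\Sigma^\delta_0(\omega)-\Sigma_0(\omega)|\le K^\delta(|t-s|+\delta)^{\frac14}.
\]
\item\label{time3} We have $\sup_{0\le s\le t\le T}(Y^\delta_t-Y^\delta_s)\to0$ in probability, where
\[
Y^\delta_t:=\mu^\delta_t(\phi)-\|\Sigma_0\|(\phi)-\int_0^t\bigl(\cB(\mu^\delta_s,\phi)+\bar V_s(A\phi)\bigr)\,\d s-\sum_k\int_0^t\bar V_s(L_k\phi)\,\d\beta^k_s .
\]
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:time}]
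Write $Z:=Z^\delta_T$, and let $C$ depend on $T$, $\phi$, and $\omega$. By Propositions~\ref{prop:transport} and~\ref{prop:bounds}, the Burkholder--Davis--Gundy inequality, and Kolmogorov's criterion,
\begin{equation}\label{holder}
I(f)\text{ and }I'(\omega)\text{ are bounded in }L^2\bigl(\Omega;C^{1/4}([0,T])\bigr)\text{ uniformly in }\delta
\end{equation}
for each smooth $f$.

\step{Proof of \eqref{time1}}
By \eqref{step_c}, \eqref{step_d}, and (DS), the process $\mu^\delta_t(\phi)-I_{\lfloor t\rfloor}(\phi)$ has total variation at most $CZ$ on $[0,T]$. By \eqref{holder}, $I(\phi)$ is tight and $I_{\lfloor t\rfloor}(\phi)-I_t(\phi)\to0$ uniformly on $[0,T]$ in probability. Tightness follows. Moreover, \eqref{step_d} gives
\[
\int_0^T|\mu^\delta_t(\phi)-\bar\mu^\delta_t(\phi)|\,\d t\le C\delta\sum_{t_j\le T}(\tau_jZ+\kappa_j)\le C\delta Z.
\]

\step{Proof of \eqref{time2}}
Let $s\le t$. The stochastic steps contribute $I'_{\lfloor t\rfloor}(\omega)-I'_{\lfloor s\rfloor}(\omega)$ to the increment, and the restarts contribute at most $C\delta$. By \eqref{step_b} and the Cauchy--Schwarz inequality, the deterministic steps contribute at most
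\[
C\sum_{s<t_j\le t}\sqrt{\tau_jZ\kappa_j}\le CZ\sqrt{t-s+\delta}.
\]
The initial term is bounded by \eqref{step_b} as well. Now use \eqref{holder}.

\step{Proof of \eqref{time3}}
By \eqref{brakke_det} and $\|\Sigma^{j+1/2}\|\le\nu^j_{\tau_j}$, the process
\[
\mu^\delta_t(\phi)-\int_0^t\cB(\mu^\delta_s,\phi)\,\d s-I_{\lfloor t\rfloor}(\phi)
\]
increases by at most $C\delta$ over any interval. By \eqref{holder} we may replace $\lfloor t\rfloor$ by $t$. It remains to replace $U$ by $\bar V$. For $t\in[t_j,t_{j+1})$, \eqref{step_c} and \eqref{transport_a} give
\[
|U_t(f)-\bar V_t(f)|\le|I_t(f)-I_{t_j}(f)|+\|f\|_\infty\kappa_j .
\]
Since $\sum_{t_j\le T}\tau_j\kappa_j^2\le\delta Z^2$, we get $\EE\int_0^T|U_t(f)-\bar V_t(f)|^2\,\d t\to0$. The same quantity is at most $C\|f\|_\infty^2$. We take $f=A\phi$ and $f=L_k\phi$, sum over $k$ by dominated convergence, and apply Doob's inequality.
\end{proof}

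\section{Convergence of the scheme}\label{sec:convergence}

\subsection{Tightness and choice of a subsequence}
Choose smooth functions $\phi_1=1,\phi_2,\dots\ge0$ that are dense among the nonnegative elements of $C^2(\TT^d)$, and smooth forms $\omega_i$ that are uniformly dense among the continuous ones. The map $\mu\mapsto(\mu(\phi_i))_i$ identifies $\cM$ with a closed subset of $\R^\N$. Let $\cX_\mu$ be the Polish space of measurable maps $[0,\infty)\to\cM$, with convergence in measure on bounded intervals. We regard $\bar\Sigma^\delta$, through $(\bar\Sigma^\delta(\omega_i))_i$, as an element of the product $\cX_\Sigma:=D([0,\infty))^\N$ of Skorokhod spaces.

\begin{proposition}[almost sure convergence]\label{prop:skorokhod}
There are $\delta_n\to0$ and, on a new probability space, copies in law $(\mu^n,\bar\mu^n,\bar\Sigma^n,\beta_n,Z^n)$ of $(\mu^{\delta_n},\bar\mu^{\delta_n},\bar\Sigma^{\delta_n},\beta,(Z^{\delta_n}_T)_{T\in\N})$ that converge almost surely in
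\[
\cX_\mu\times\cX_\mu\times\cX_\Sigma\times C([0,\infty))^\N\times\R^\N
\]
to a limit of the form $(\mu,\mu,\Sigma,\beta,Z)$. Almost surely, $\Sigma$ is a weakly continuous path of cycles starting at $\Sigma_0$, we have $\|\Sigma_t\|\le\mu_t$ for almost every $t$, and
\begin{equation}\label{limit_bound}
\esssup_{t\le T}|\mu_t|+\int_0^T\cW(\mu_t)\,\d t\le Z_T\quad\text{for }T\in\N .
\end{equation}
All moments of $Z_T$ are finite. The $\beta^k$ are independent Wiener processes for the usual augmentation $(\cF_t)$ of the filtration generated by the restrictions of $(\mu,\Sigma,\beta)$ to $[0,t]$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:skorokhod}]
Tightness can be checked in each coordinate, where it follows from Propositions~\ref{prop:bounds} and~\ref{prop:time}. Skorokhod's theorem gives the copies. The first two limits agree by Proposition~\ref{prop:time}~\eqref{time1}. By Proposition~\ref{prop:time}~\eqref{time2}, each $\Sigma(\omega_i)$ is continuous and has the right initial value, so $\bar\Sigma^n(\omega_i)$ converges locally uniformly. For $t<T$, the $\bar\Sigma^n_t$ are cycles of mass at most $Z^n_T$. Hence $\Sigma_t$ is a cycle of mass at most $Z_T$. The inequality $\|\bar\Sigma^n_t\|\le\bar\mu^n_t$ passes to the limit for almost every $t$ by lower semicontinuity. The bound \eqref{limit_bound} follows from \eqref{apriori} and Lemma~\ref{lem:in_measure}, and the moments of $Z_T$ are finite by Fatou's lemma.

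Finally, the restriction of $(\mu^n,\bar\mu^n,\bar\Sigma^n,\beta_n)$ to $[0,t]$ is independent of the increments of $\beta_n$ after $t$. This persists in the limit. It also persists under the usual augmentation, because $\beta$ is continuous.
\end{proof}

\subsection{Recovering Brakke's inequality}
We use the following fact from \cite[Lemma~2.1]{DGT}. Suppose that cylindrical Wiener processes converge in probability, and that predictable integrands, each for its own filtration, converge in $L^2(0,T;\ell^2)$ in probability. Then the It\^o integrals converge in $L^2(0,T)$ in probability. Our integrands are defined for almost every time, and limits of backward time averages provide predictable representatives.

\begin{proof}[Proof of Theorem~\ref{th:existence}]
Fix $\phi=\phi_i$. Put
\[
J_t:=\int_0^tV_s(A\phi)\,\d s+\sum_k\int_0^tV_s(L_k\phi)\,\d\beta^k_s,
\]
and define $J^n$ in the same way from $\bar\mu^n$ and $\beta_n$. Almost surely, $\sup_nZ^n_T<\infty$, so Lemma~\ref{lem:in_measure} applies both to $\mu^n$ and to $\bar\mu^n$. Since $\sum_k\|L_k\phi\|_\infty^2<\infty$, the integrands of $J^n$ converge almost surely in $L^2(0,T)$ and $L^2(0,T;\ell^2)$, respectively. Thus $J^n\to J$ in $L^2(0,T)$ in probability.

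Let $Y^n$ be the process of Proposition~\ref{prop:time}~\eqref{time3} formed from the copies. By equality of laws and $Y_0^\delta=0$, the essential suprema over $s<t\le T$ of $(Y^n_t-Y^n_s)_+$ and of $(Y^n_t)_+$ tend to zero in probability. We pass to a subsequence along which, almost surely and for all $i$ and $T$, these suprema tend to zero and $(\mu^n_t,J^n_t)\to(\mu_t,J_t)$ for almost every $t$. By Lemma~\ref{lem:in_measure},
\begin{equation}\label{limit_ineq}
\mu_t(\phi)-\mu_s(\phi)\le\int_s^t\cB(\mu_{t'},\phi)\,\d t'+J_t-J_s
\end{equation}
for almost all $s<t$. The same holds for $s=0$ and almost all $t$, with $\|\Sigma_0\|$ in place of $\mu_s$.

Consequently each $\mu(\phi_i)$ agrees almost everywhere with the sum of a continuous and a nonincreasing function. So $\mu_t:=\lim_{h\searrow0}h^{-1}\int_t^{t+h}\mu_s\,\d s$ defines an adapted c\`adl\`ag representative. It satisfies \eqref{limit_ineq} for all $s\le t$, and $\mu_0\le\|\Sigma_0\|$. By density, \eqref{limit_ineq} extends to every smooth $\phi\ge0$, and \eqref{moments} follows from \eqref{limit_bound}. As $\Sigma$ is continuous and $\mu$ is right-continuous, $\|\Sigma_t\|\le\mu_t$ holds for all $t\ge0$. In particular $\mu_0=\|\Sigma_0\|$.
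\end{proof}

\section{Monotonicity formula and tangent flows}\label{sec:mono}
From now on $\mu$ is an arbitrary stochastic Brakke flow, and $t_0,t_1,t_2$ no longer refer to the scheme.

\subsection{A pathwise Brakke inequality}
Let $\langle w\rangle:=(1+|w|^2)^{1/2}$, and let $X$ be the separable Hilbert space of functions on $\R^d$ with norm
\[
\|\psi\|_X^2:=\sum_{|\alpha|\le d+4}\int\langle w\rangle^{2d+8}|\partial^\alpha\psi|^2\,\d w .
\]
By Sobolev embedding, $|\partial^\alpha\psi(w)|\le C\|\psi\|_X\langle w\rangle^{-d-4}$ for $|\alpha|\le3$. We write $\psi^{z,r}(x):=r^{-m}\psi((x-z)/r)$.

\begin{proposition}\label{prop:pathwise}
Let $\gamma\in(0,1)$ and $0<t_0<T$. Almost surely there is $K<\infty$ with the following properties. For all $z\in\R^d$, $r\in(0,1]$, and $t\in[t_0,T]$,
\begin{equation}\label{density}
\mu_t(B_r(z))\le Kr^m .
\end{equation}
For all $y\in\R^d$, $r\in(0,1]$, $[t_1,t_2]\subset[t_0,T]$ with $t_2-t_1\le r^2$, and all nonnegative $\psi\in C^1([t_1,t_2];X)$, we have, with $z_t:=\Phi_t(y)$,
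\begin{equation}\label{pathwise}
\begin{aligned}
\Bigl[\mu_t(\psi_t^{z_t,r})\Bigr]_{t=t_1}^{t_2}&\le\int_{t_1}^{t_2}\Bigl(\cB(\mu_t,\psi_t^{z_t,r})+\mu_t\bigl((\partial_t\psi_t)^{z_t,r}\bigr)\Bigr)\,\d t\\
&\quad+Kr^\gamma\sup_t\bigl(\|\psi_t\|_X+r^2\|\partial_t\psi_t\|_X\bigr).
\end{aligned}
\end{equation}
\end{proposition}

The null set and $K$ do not depend on $y$, $r$, $t_1$, $t_2$, or $\psi$. These may therefore be chosen with knowledge of the whole path.

\begin{proof}[Proof of Proposition~\ref{prop:pathwise}]
For large $R\in\N$ let $\zeta:=T\wedge\inf\{t:\|D\Phi_t\|_\infty\ge R\}$. Almost surely $\zeta=T$ for some $R$, so it suffices to argue up to time $\zeta$. Fix $p>2(d+1)$ with $\gamma':=1-(d+2)/p>\gamma$. Constants may depend on $p$, $R$, and $T$. Set $r_i:=2^{-i}$, $s_i:=(t_0-r_i^2)_+$, and
\[
\Lambda_i:=\sup_{s_i\le t\le\zeta}\ \sup_{z\in\R^d}\int\rho(x-z,r_i^2)\,\d\mu_t(x),\qquad\lambda_i:=\|\Lambda_i\|_{L^p(\Omega)},
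\]
with $\sup\emptyset=0$. Each $\lambda_i$ is finite by \eqref{moments}. In the first three steps $r=r_i$.

\step{Step 1: It\^o's formula along a trajectory}
On functions of $(x,S,z)$ let $\tilde L_k:=L_k+\xi_k(z)\cdot\nabla_z$; the two summands commute. For fixed $y$ and $0\le\psi\in C_c^\infty(\R^d)$ we apply Lemma~\ref{lem:product} to the periodization of $\psi^{z_t,r}$. It shows that, almost surely,
\begin{equation}\label{frozen}
t\mapsto\mu_t(\psi^{z_t,r})-\int_0^t\cB(\mu_s,\psi^{z_s,r})\,\d s-E^y_t(\psi)\quad\text{is nonincreasing on }[0,\zeta],
\end{equation}
where
\[
E^y_t(\psi):=\frac12\sum_k\int_0^{t\wedge\zeta}V_s\bigl(\tilde L_k^2\psi^{z,r}\bigr)\big|_{z=z_s}\,\d s+\sum_k\int_0^{t\wedge\zeta}V_s\bigl(\tilde L_k\psi^{z,r}\bigr)\big|_{z=z_s}\,\d\beta^k_s .
\]
Put $w:=(x-z)/r$ and
\[
\eta_k:=\frac{\xi_k(x)-\xi_k(z)}r,\qquad\eta'_k:=\frac{(D\xi_k\,\xi_k)(x)-(D\xi_k\,\xi_k)(z)}r .
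\]
With $\psi$ and its derivatives evaluated at $w$, we compute
\begin{align*}
r^m\tilde L_k\psi^{z,r}&=\eta_k\cdot\nabla\psi+q_k\psi,\\
r^m\tilde L_k^2\psi^{z,r}&=\nabla^2\psi(\eta_k,\eta_k)+(\eta'_k+2q_k\eta_k)\cdot\nabla\psi+(L_kq_k)\psi .
\end{align*}
Let $c_k:=\|\xi_k\|_{C^2}$. Then $|\eta_k|+r|\nabla_z\eta_k|\le Cc_k\langle w\rangle$, and the same holds for $\eta_k'$ with $c_k^2$. Thus, for $n=1,2$,
\begin{equation}\label{coefficients}
|\tilde L_k^n\psi^{z,r}|+r|\nabla_z\tilde L_k^n\psi^{z,r}|\le Cc_k^n\,r^{-m}\langle w\rangle^{-d-1}\|\psi\|_X .
\end{equation}
In particular $E^y$ is an It\^o process in the Hilbert space $X^*$. It is periodic in $y$.

\step{Step 2: Chaining}
Covering $\R^d$ by balls of radius $r$ gives $\int r^{-m}\langle w\rangle^{-d-1}\,\d\mu_t\le C\Lambda_i$ for all $z$ and $s_i\le t\le\zeta$. Also $|\Phi_t(y)-\Phi_t(y')|\le R|y-y'|$ for $t\le\zeta$. By \eqref{coefficients} and the Burkholder--Davis--Gundy inequality in $X^*$, we obtain for $s_i\le s\le t$
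\begin{align*}
\|E^y_t-E^y_s\|_{L^p(\Omega;X^*)}&\le C\lambda_i\sqrt{t-s},\\
\|(E^y_t-E^y_s)-(E^{y'}_t-E^{y'}_s)\|_{L^p(\Omega;X^*)}&\le C\lambda_i\sqrt{t-s}\;|y-y'|/r .
\end{align*}
By \eqref{moments}, the same bounds hold for all $s\ge0$ with some $r$-dependent constant. So $E$ has a version that is continuous in $(y,t)$.

Consider a cell consisting of a cube of side $r$ and an interval $[s,s+2r^2]$ with $s\ge s_i$. After rescaling the cell to the unit cube of $\R^{d+1}$, the field $E^y_t-E^y_s$ is $\frac12$-H\"older continuous in $L^p(\Omega;X^*)$ with constant $C\lambda_ir$, and it vanishes for $t=s$. By Kolmogorov's theorem, its supremum over the cell has $L^p$-norm at most $C\lambda_ir$. We need at most $Cr^{-d-2}$ cells, with time intervals overlapping by half, to cover $[0,1]^d\times[s_i,T]$. Hence
\begin{equation}\label{chaining}
K_i:=\sup_y\ \sup_{s_i\le s\le t\le s+r_i^2}\|E^y_t-E^y_s\|_{X^*}\quad\text{satisfies}\quad\|K_i\|_{L^p(\Omega)}\le C\lambda_ir_i^{\gamma'} .
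\end{equation}

\step{Step 3: All test functions at once}
Outside one null set, \eqref{frozen} holds for all $i$, all rational $y$, and a countable set of $\psi$ that is dense among the nonnegative elements of $X$. All terms in \eqref{frozen} are continuous in $(y,\psi)$, since $\int_0^T\cW(\mu_t)\,\d t<\infty$. So \eqref{frozen} holds for all $y$ and all nonnegative $\psi\in X$.

Now let $\psi$ depend on $t\in[t_1,t_2]\subset[s_i,\zeta]$, with $t_2-t_1\le r^2$. Take a partition $(u_n)$ of this interval and apply \eqref{frozen} to $\psi_{u_n}$ on $[u_n,u_{n+1}]$. Summation by parts gives
\[
\Bigl|\sum_n(E^y_{u_{n+1}}-E^y_{u_n})(\psi_{u_n})\Bigr|\le K_i\Bigl(\sup_t\|\psi_t\|_X+\int_{t_1}^{t_2}\|\partial_t\psi_t\|_X\,\d t\Bigr).
\]
As the mesh tends to zero, the other sums converge to the integral in \eqref{pathwise}, by dominated convergence and the right-continuity of $\mu$. Thus \eqref{pathwise} holds on $[s_i,\zeta]$ for $r=r_i$, with $K_i$ in place of $Kr^\gamma$.

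\step{Step 4: Induction on the scale}
Let $r_i^2\le t_0$, $t_2\in[s_{i+1},\zeta]$, and $z\in\R^d$. Then $t_1:=t_2-\frac34r_i^2\ge s_i$. Apply Step~3 with
\[
y=\Phi_{t_2}^{-1}(z),\qquad\psi_t=\rho\bigl(\cdot\,,\tfrac14+(t_2-t)/r_i^2\bigr).
\]
The integral in \eqref{pathwise} is nonpositive by Huisken's identity \eqref{huisken}. We conclude that $\Lambda_{i+1}\le\Lambda_i+CK_i$. By \eqref{chaining},
\[
\lambda_{i+1}\le\bigl(1+Cr_i^{\gamma'}\bigr)\lambda_i ,
\]
so $\sup_i\lambda_i<\infty$. Using \eqref{chaining} again, $\sum_ir_i^{-\gamma}K_i$ lies in $L^p(\Omega)$. It is therefore finite almost surely, and then so is $\sup_i\Lambda_i$. This proves \eqref{density}, and \eqref{pathwise} for $r=r_i$. A general $r$ is reduced to $r_i\in[r,2r)$ by a dilation of $\psi$, which is bounded on $X$.
\end{proof}

For the rest of this section we fix a path for which Proposition~\ref{prop:pathwise} holds for all $\gamma$, $t_0$, and $T$. Enlarging $K$, we may assume
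\begin{equation}\label{flow_holder}
\|D\Phi_{s,t}-I\|_\infty\le K|t-s|^{\frac\gamma2}\quad\text{for }s,t\in[0,T].
\end{equation}

\subsection{The Gaussian density}
\begin{proof}[Proof of Theorem~\ref{th:monotonicity}]
We prove a weighted version, which is needed in \S\ref{sec:regularity}. Let $v\in\R^d$, $f(w):=(1+v\cdot w)^2$, and $y:=\Phi_s^{-1}(x)$. Split $[t_1,t_2]$ at the times $s-4^{-i}(s-t_1)$. On the $i$-th piece use \eqref{pathwise} with
\[
r=2^{-i}\sqrt{s-t_1},\qquad\psi_t(w)=f(rw)\,\rho\bigl(w,(s-t)/r^2\bigr).
\]
There $(s-t)/r^2\in[\frac14,1]$, so the supremum in \eqref{pathwise} is at most $C(1+|v|^2r^2)$. The errors form a geometric series. Since $f$ is nonnegative and convex, \eqref{huisken} yields, with a larger $K$,
\begin{equation}\label{weighted_full}
\Bigl[\int f\rho\,\d\mu_t\Bigr]_{t_1}^{t_2}+\int_{t_1}^{t_2}\!\!\int\Bigl|H+\frac{S^\perp w}{2(s-t)}\Bigr|^2f\rho\,\d V_t\,\d t\le K(s-t_1)^{\frac\gamma2}\bigl(1+|v|^2(s-t_1)\bigr),
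\end{equation}
where $f\rho$ stands for $f(w)\rho(w,s-t)$ with $w=x'-\Phi_{s,t}(x)$. For $v=0$ this is \eqref{monotonicity}.

By \eqref{monotonicity}, the limit $\Theta(\bx)$ exists, and $\Theta(\bx)\le\Theta(\bx,t)+K(s-t)^{\gamma/2}$. The right-hand side is continuous in $\bx$ for fixed $t$, so $\Theta$ is upper semicontinuous. Right-continuity of $\mu$ gives $\supp\mu_t\subset\Gamma_t$ for every $t>0$. Hence $\Theta=0$ outside $\Gamma$.

\step{Lower bound}
Suppose $\mu_s$ has an approximate tangent plane at $x$ with multiplicity $\theta$. Apply \eqref{monotonicity} at the point $(\Phi_{s,s+\eps}(x),s+\eps)$ with $t_2=s$. As $\eps\searrow0$ we get
\[
\theta\le\liminf_{\eps\searrow0}\int\rho(x'-x,\eps)\,\d\mu_s(x')\le\Theta(\bx,t_1)+K(s-t_1)^{\frac\gamma2}.
\]
So $\Theta(\bx)\ge\theta$. Points of this kind with $\theta\ge1$ are dense in $\Gamma$. By upper semicontinuity, $\Theta\ge1$ on $\Gamma$.

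\step{Upper bound}
For almost every $s$, the measure $\mu_s$ is rectifiable and $\mu$ is continuous at $s$. Fix such an $s$ and a compact subset $F$ of an $m$-dimensional $C^1$ submanifold of $\R^d$. Put
\[
h_t(x'):=\int_F\rho\bigl(x'-\Phi_{s,t}(x),s-t\bigr)\,\d\cH^m(x).
\]
By \eqref{flow_holder}, $\limsup_{t\nearrow s}\|h_t\|_\infty\le1$. Outside any neighborhood of $F$, the functions $h_t$ tend to zero with Gaussian tails. By Fatou's lemma,
\[
\int_F\Theta(x,s)\,\d\cH^m(x)\le\liminf_{t\nearrow s}\mu_t(h_t)\le\mu_s(F).
\]
As $F$ is arbitrary, $\Theta(\cdot,s)$ is at most the multiplicity, $\mu_s$-almost everywhere.
\end{proof}

By \eqref{density}, $\int(|w|+|w|^2)\rho(w,s-t)\,\d\mu_t\to0$ as $t\nearrow s$. Letting $t_2\nearrow s$ in \eqref{weighted_full} therefore gives
\begin{equation}\label{weighted}
\Theta(\bx)\le\int(1+v\cdot w)^2\rho(w,s-t)\,\d\mu_t+K(s-t)^{\frac\gamma2}\bigl(1+|v|^2(s-t)\bigr)\quad\text{for all }v\in\R^d .
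\end{equation}

\subsection{Tangent flows}
For $\bx=(x,s)$ with $s>0$, and for $r>0$, consider the rescaling
\[
\mathcal D_r(x',t):=\bigl(r^{-1}(x'-\Phi_{s,t}(x)),\,r^{-2}(t-s)\bigr)
\]
and the measures $\nu^r_\tau(B):=r^{-m}\mu_t(\Phi_{s,t}(x)+rB)$, where $t=s+r^2\tau$.

\begin{proposition}[tangent flows]\label{prop:tangent}
Every sequence $r_i\searrow0$ has a subsequence along which $\nu^{r_i}_\tau\to\nu_\tau$ for all $\tau<0$. The limit is a Brakke flow in $\R^d$ without noise, it is invariant under parabolic dilations, and $\int\rho(w,-\tau)\,\d\nu_\tau=\Theta(\bx)$. If moreover $\mathcal D_{r_i}(\bx_i)\to(p,\sigma)$ with $\sigma\le0$, then
\begin{equation}\label{usc_tangent}
\limsup_i\Theta(\bx_i)\le\int\rho(w-p,\sigma-\tau)\,\d\nu_\tau(w)\quad\text{for all }\tau<\sigma .
\end{equation}
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:tangent}]
Fix a bounded interval of times $\tau$. By Proposition~\ref{prop:pathwise}, $\nu^r_\tau(B_R(z))\le KR^m$ for $R\le1/r$, and $\nu^r$ satisfies \eqref{brakke_det} up to an error $O(r^\gamma)$ for each nonnegative $\phi\in C_c^\infty(\R^d)$. For $\chi\in C_c^\infty(\R^d)$ we have
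\[
\cB(\nu,\chi^2)\le-\frac12\int\chi^2|H|^2\,\d\nu+2\int|\nabla\chi|^2\,\d\nu .
\]
So $\iint\chi^2|H|^2\,\d\nu^r_\tau\,\d\tau$ is bounded, and $\nu^r_\tau(\chi^2)-C\tau$ is within $O(r^\gamma)$ of a nonincreasing function. Helly's theorem and a diagonal argument give convergence for all $\tau<0$. By Lemma~\ref{lem:in_measure}, applied on balls, the limit is a Brakke flow.

The density bound controls the Gaussian tails, so $\int\rho(w,-\tau)\,\d\nu_\tau=\lim_i\Theta(\bx,s+r_i^2\tau)=\Theta(\bx)$. A Brakke flow on which this integral is constant is invariant under parabolic dilations (cf.~\cite[proof of Lemma~8]{Ilmanen95}). Finally, by \eqref{flow_holder}, $\Theta(\bx_i,s+r_i^2\tau)$ converges to the right-hand side of \eqref{usc_tangent}. Now \eqref{usc_tangent} follows from \eqref{monotonicity}.
\end{proof}

\section{Partial regularity and uniqueness}\label{sec:regularity}

\subsection{Improvement of flatness}
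We keep the path fixed. Let $\bx_0=(x_0,s_0)\in\cR$ and $\theta:=\Theta(\bx_0)$, so that $\Theta\ge\theta\ge1$ on $\Gamma$ near $\bx_0$. We take $\gamma=\frac12$, $t_0=s_0/2$, and $T=2s_0$. Constants may now depend on $K$ and $\theta$. The first lemma is a standard cone argument (cf.~\cite{White}).

\begin{lemma}\label{lem:plane}
Every tangent flow at $\bx_0$ equals $\theta\,\cH^m\rest P$ for some $P\in G$, and $\theta\in\N$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:plane}]
Let $(p,\sigma)$ with $\sigma<0$ lie in the support of $\nu_\tau\,\d\tau$. It is a limit of rescaled points of $\Gamma$, so the integral in \eqref{usc_tangent} is at least $\theta$. By \eqref{huisken} it is nonincreasing in $\tau$, and by self-similarity it tends to $\theta$ as $\tau\to-\infty$. It is therefore constant, and its dissipation vanishes. The same applies to $(\lambda p,\lambda^2\sigma)$ for $\lambda>0$. Hence, at almost every $(w,S,\tau)$,
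\[
H=-\frac{S^\perp(w-\lambda p)}{2(\lambda^2\sigma-\tau)}\quad\text{for all small rational }\lambda>0 .
\]
Differentiating at $\lambda=0$ gives $S^\perp p=0$. Letting $(p,\sigma)$ run through a countable dense set, we find one plane $P$ that carries every $\nu_\tau$. By Lemma~\ref{lem:varifolds}~\eqref{constancy} and self-similarity, $\nu_\tau$ is a fixed integer multiple of $\cH^m\rest P$. That integer equals $\int\rho(w,-\tau)\,\d\nu_\tau=\theta$.
\end{proof}

For $\bx=(x,s)$ and $\bx'=(x',t)$ with $t\le s$ write
\[
w:=x'-\Phi_{s,t}(x),\qquad\varrho:=\max\{|w|,\sqrt{s-t}\}.
\]
We call $\Gamma$ \emph{$(\eps,P)$-flat at $(\bx,r)$} if
\begin{equation}\label{flat}
|P^\perp w|\le\eps r\max\{1,\varrho/r\}^2\quad\text{for all }\bx'\in\Gamma\text{ with }t_0\le t\le s .
\end{equation}
This holds automatically when $\varrho\ge r/\eps$. The idea of deriving flatness from Ecker's weighted monotonicity formula \cite{Ecker} with convex weights is taken from \cite{DGS}. There it gives a Harnack inequality, which is followed by a compactness argument. We instead optimize over the weights in \eqref{weighted}, which expresses the height as a Gaussian average of earlier heights.

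\begin{lemma}[improvement of flatness]\label{lem:improvement}
There are $\vartheta,\eps_0\in(0,1)$, $C_1<\infty$, and a neighborhood $O$ of $\bx_0$ with the following property. Suppose $\bx\in\Gamma\cap O$, $r^{1/4}\le\eps\le\eps_0$, and $\Gamma$ is $(\eps,P)$-flat at $(\bx,r)$. Then $\Gamma$ is $(\vartheta^{1/4}\eps,P')$-flat at $(\bx,\vartheta r)$ for some $P'$ with $|P'-P|\le C_1\eps$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:improvement}]
Let $\eta\in(0,1)$ be small. It is fixed at the end, and the constants $C$ do not depend on it. Put $t_*:=s-2r^2$. We can choose $O$ and $\eps_0\le\sqrt\eta$ so small that all $\bx'=(x',t)\in\Gamma$ with $t\le s$ and $\varrho\le r$ satisfy
\begin{equation}\label{pinch}
\Theta(\bx')\ge\theta,\qquad|\Theta(\bx',t_*)-\theta|\le\eta .
\end{equation}
Indeed, pick $t_1<s_0$ with $\Theta(\bx_0,t_1)+K(s_0-t_1)^{1/4}<\theta+\eta$. This inequality persists for points near $\bx_0$. Since $r\le\eps_0^4$, both bounds on $\Theta(\bx',t_*)$ then follow from \eqref{monotonicity}.

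Let $\nu:=\nu^r_{-2}$ be the rescaling of $\mu_{t_*}$ about $\bx$, and define
\[
u(p,\sigma):=\frac1\theta\int P^\perp q\;\rho(q-p,\sigma)\,\d\nu(q)\quad\text{for }|p|\le2,\ 1\le\sigma\le2 .
\]
By \eqref{flat}, $|P^\perp q|\le\eps(2+|q|^2)$ on $\supp\nu$. By \eqref{density}, unit balls have $\nu$-measure at most $K$. Hence
\begin{equation}\label{u_bound}
\|u\|_{C^2}\le C\eps .
\end{equation}

Take $\bx'$ as in \eqref{pinch}, and put
\[
p:=\frac wr,\qquad\sigma:=\frac{t-t_*}{r^2}\in[1,2],\qquad p':=\frac{\Phi_{t,t_*}(x')-\Phi_{s,t_*}(x)}r .
\]
By \eqref{flow_holder}, $|p'-p|\le Cr^{1/2}\le C\eps^2$. Set $h:=\eps+|P^\perp p'|$ and
\[
b:=\int P^\perp(q-p')\,\rho(q-p',\sigma)\,\d\nu(q)=\theta\,u(p',\sigma)-\Theta(\bx',t_*)\,P^\perp p' .
\]
For $v\in P^\perp$, apply \eqref{weighted} at the point $\bx'$, at the time $t_*$, and with the vector $v/r$. Expanding the square and using \eqref{pinch}, we get
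\[
0\le\eta+2\,v\cdot b+C|v|^2h^2+C\eps^2(1+|v|^2).
\]
Choosing $v$ opposite to $b$ with $|v|=\sqrt\eta/h$ gives $|b|\le C\sqrt\eta\,h$. By \eqref{pinch}, it follows that $|P^\perp p'-u(p',\sigma)|\le C\sqrt\eta\,h$. For small $\eta$, this and \eqref{u_bound} imply $h\le C\eps$. Therefore
\begin{equation}\label{representation}
|P^\perp p-u(p,\sigma)|\le C\sqrt\eta\,\eps .
\end{equation}

The choice $\bx'=\bx$ shows $|u(0,2)|\le C\sqrt\eta\,\eps$. Let $Q:=D_pu(0,2)$, a linear map into $P^\perp$ with $|Q|\le C\eps$. Taylor's formula and \eqref{representation} give
\[
|(P^\perp-Q)p|\le C\eps\bigl(\sqrt\eta+\varrho^2/r^2\bigr).
\]
For small $\eps_0$, the kernel $P'$ of $P^\perp-Q$ is an $m$-plane with $|P'-P|\le C\eps$ and $|P'^\perp p|\le2|(P^\perp-Q)p|$. So there is $C_1$, independent of $\eta$, with $|P'-P|\le C_1\eps$ and
\[
|P'^\perp w|\le C_1\eps r\bigl(\sqrt\eta+\varrho^2/r^2\bigr)\quad\text{for }\varrho\le r.
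\]
After enlarging $C_1$, this also holds for $\varrho\ge r$, by \eqref{flat} and $|P'-P|\le C\eps$. Choose $\vartheta$ with $2C_1\le\vartheta^{-3/4}$, and then $\eta\le\vartheta^4$. The right-hand side is then at most $\vartheta^{-3/4}\eps r\max\{\vartheta,\varrho/r\}^2$, which is the required bound.
\end{proof}

\begin{proposition}\label{prop:c1alpha}
Let $P$ be the plane of a tangent flow at $\bx_0$, and let $\eps'>0$. There are a neighborhood $O'$ of $\bx_0$, a constant $C$, and planes $P_\bx$ for $\bx\in\Gamma\cap O'$, such that $|P_\bx-P|\le\eps'$ and
\begin{equation}\label{c1alpha}
|P_\bx^\perp w|\le C\varrho^{5/4}\quad\text{for all }\bx'\in\Gamma\text{ with }t_0\le t\le s .
\end{equation}
Moreover $\Theta(\bx)=\theta$, and the only tangent flow at $\bx$ is $\theta\,\cH^m\rest P_\bx$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:c1alpha}]
Fix $\eps\le\eps_0$, and let $r_i\le\eps^4$ be scales that produce the given tangent flow. We claim that, for some $i$, $\Gamma$ is $(\eps,P)$-flat at $(\bx,r_i)$ for all $\bx$ near $\bx_0$. Otherwise, for each $i$ there are $\bx_i$, as close to $\bx_0$ as we like, and $\bx_i'\in\Gamma$ violating \eqref{flat}. This forces $\varrho\le r_i/\eps$ and $|P^\perp w|\ge\eps r_i$. So the rescalings of $\bx'_i$ about $\bx_0$ have a limit point $(p,\sigma)$ with $\sigma\le0$ and $|P^\perp p|\ge\eps$. Now \eqref{usc_tangent} with $\tau=\sigma-1$ gives $\theta\le\theta\exp(-\eps^2/4)$, a contradiction.

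The condition $r^{1/4}\le\eps$ is preserved by Lemma~\ref{lem:improvement}, so we can iterate it at every $\bx\in\Gamma$ near $\bx_0$. The planes converge geometrically to some $P_\bx$, with $|P_\bx-P|\le C_1\eps/(1-\vartheta^{1/4})$. This is at most $\eps'$ for small $\eps$. For $\vartheta^{n+1}r_i<\varrho\le\vartheta^nr_i$, the $n$-th iterate gives $|P_\bx^\perp w|\le C\vartheta^{5n/4}r_i$. This proves \eqref{c1alpha}, which is trivial for $\varrho\ge r_i$.

By \eqref{c1alpha}, every tangent flow at $\bx$ is carried by $P_\bx$. By Lemma~\ref{lem:varifolds}~\eqref{constancy}, it equals $\Theta(\bx)\cH^m\rest P_\bx$, and $\Theta(\bx)\in\N$. As $\theta\le\Theta<\theta+1$ on $\Gamma$ near $\bx_0$, we conclude that $\Theta(\bx)=\theta$.
\end{proof}

\subsection{A maximum principle}
The error in \eqref{pathwise} is too large to detect second derivatives. For these we use test functions that are transported by the noise. For $f(t,y)$ of class $C^{1,2}$, let $\tilde f_t:=f_t\circ\Phi_t^{-1}$ and
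\[
\Box f(t,x,S):=(\partial_tf_t)\bigl(\Phi_t^{-1}(x)\bigr)-\dv_S\nabla\tilde f_t(x).
\]
If $\tilde f_t$ vanishes on a smooth surface $M_t$, then $\dv_{T_xM_t}\nabla\tilde f_t=-H\cdot\nabla\tilde f_t$ there. Hence a sufficiently regular family $M_t$ is a classical solution if and only if
\begin{equation}\label{classical}
\Box f(t,x,T_xM_t)=0\quad\text{on }M_t
\end{equation}
for the components $f$ of a local defining function of $\Phi_t^{-1}(M_t)$. The next lemma extends the maximum principle for Brakke flows (cf.~\cite{AS} and the appendix of \cite{DGS}).

\begin{lemma}[maximum principle]\label{lem:maximum}
Almost surely, the following holds for all $0\le t_1<t_2$, $c>0$, and $f\in C^{1,2}([t_1,t_2]\times\TT^d)$. Suppose that $\tilde f_{t_1}<0$ on $\supp\mu_{t_1}$, and that $\Box f\le-c$ holds $V_t\,\d t$-almost everywhere on $\{\tilde f>-c\}$. Then $\tilde f_t\le0$ on $\supp\mu_t$ for all $t\in[t_1,t_2]$.
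\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:maximum}]
First let $f$ be a polynomial in $t$ and a trigonometric polynomial in $y$, with rational coefficients. Let $\chi\ge0$ be smooth and convex, vanishing exactly on $(-\infty,0]$. Then $\phi_t:=\chi(\tilde f_t)$ solves the transport equation
\[
\d\phi=\chi'(\tilde f)\,(\partial_tf)\circ\Phi_t^{-1}\,\d t-\sum_k\xi_k\cdot\nabla\phi\circ\d\beta^k .
\]
We insert this in Lemma~\ref{lem:product} and use
\[
L_k^2\phi=(\xi_k\cdot\nabla)^2\phi+2q_k\,\xi_k\cdot\nabla\phi+(L_kq_k)\phi .
\]
All noise terms that contain derivatives of $\phi$ cancel. Moreover, by \eqref{first_var} and convexity,
\[
\cB(\mu_t,\phi_t)\le-V_t\bigl(\chi'(\tilde f)\dv_S\nabla\tilde f\bigr).
\]
With $Y_t:=\mu_t(\phi_t)$ and $h_t:=V_t(\chi'(\tilde f)\,\Box f)$ we arrive at
\[
\d Y=h\,\d t+Y\,\d N-\d D,\qquad\d N:=\frac{V_t(\phi_t\,A1)}{Y_t}\,\d t+\sum_k\frac{V_t(\phi_tq_k)}{Y_t}\,\d\beta^k,
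\]
where $D$ is nondecreasing and $0/0:=0$. The coefficients of $N$ are bounded, so its stochastic exponential $\mathcal E$ is positive and continuous. By It\^o's formula, $\d(Y/\mathcal E)=(h\,\d t-\d D)/\mathcal E$. Thus, outside a null set that is the same for all these countably many $f$,
\[
Y_{t_1}=0\ \text{ and }\ h\le0\text{ a.e.\ on }[t_1,t_2]\quad\text{imply}\quad Y=0\text{ on }[t_1,t_2].
\]
Now approximate a general $f$ in $C^{1,2}$ by such polynomials $f^n$. By the strict inequalities in the hypothesis, $Y_{t_1}=0$ and $h\le0$ hold for $f^n$ when $n$ is large. So $\tilde f^n_t\le0$ on $\supp\mu_t$, and we let $n\to\infty$.
\end{proof}

\subsection{Recovering a classical solution}
\begin{proof}[Proof of Theorem~\ref{th:regularity}]
Statement \eqref{it:unit} follows from Theorem~\ref{th:monotonicity}, and $\cR$ is open in $\Gamma$ by Proposition~\ref{prop:c1alpha}. For density we argue as Allard \cite{Allard} does in the stationary case. By Theorem~\ref{th:monotonicity}, the points where $\Theta$ is an integer are dense in $\Gamma$. Given an open set $O$ that meets $\Gamma$, let $\theta$ be the least integer value of $\Theta$ on $\Gamma\cap O$. By upper semicontinuity, $\Theta\ge\theta$ on all of $\Gamma\cap O$. So every point of $\Gamma\cap O$ with $\Theta=\theta$ lies in $\cR$. This proves \eqref{it:dense}.

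It remains to prove \eqref{it:smooth} at $\bx_0=(x_0,s_0)\in\cR$.

\step{Step 1: Lagrangian coordinates}
Let $\hat\Gamma:=\{(y,t):(\Phi_t(y),t)\in\Gamma\}$, and translate the $y$-coordinates so that $\Phi_{s_0}^{-1}(x_0)=0$. For $\bx=(\Phi_s(y),s)\in\Gamma$ near $\bx_0$, put $\hat P_{y,s}:=D\Phi_s(y)^{-1}P_\bx$, and let $\hat P:=\hat P_{0,s_0}$. By \eqref{flow_holder},
\[
\Phi_t(\bar y)-\Phi_t(y)=D\Phi_s(y)(\bar y-y)+O\bigl(|\bar y-y|^2+|\bar y-y|\,|s-t|^{1/4}\bigr).
\]
So Proposition~\ref{prop:c1alpha}, with small $\eps'$, gives
\begin{equation}\label{lagrange}
|\hat P_{y,s}-\hat P|\le\tfrac1{10},\qquad|\hat P_{y,s}^\perp(\bar y-y)|\le C\bigl(|\bar y-y|+\sqrt{s-t}\bigr)^{5/4}
\end{equation}
for all $(y,s),(\bar y,t)\in\hat\Gamma$ near $(0,s_0)$ with $t\le s$. Write $y=(y',y'')\in\hat P\times\hat P^\perp$, and let
\[
\mathcal Z:=\{|y'|\le4R,\ |y''|\le4R\}\times[s_0-R^2,s_0].
\]
For small $R$, \eqref{lagrange} shows that $|y''|\le R$ on $\hat\Gamma\cap\mathcal Z$, and that each time slice of $\hat\Gamma\cap\mathcal Z$ is a $1$-Lipschitz graph over a subset of $\hat P$. Since $\Theta(\bx_0)>0$, there is $s_1\in(s_0-R^2,s_0)$ such that each slice with $s\in[s_1,s_0]$ contains a point with $|y|\le R$.

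\step{Step 2: The graphs have no holes}
Fix $s\in[s_1,s_0]$ and $b\in\hat P$ with $|b|\le R$. For large $\lambda$, minimize
\[
|y'-b|+\lambda(s-t)\quad\text{over the compact set }\hat\Gamma\cap\mathcal Z\cap\{t\le s\}.
\]
The minimum is at most $2R$, so a minimizer $(y,t)$ satisfies $|y'|\le3R$ and $s-t\le2R/\lambda$. Suppose $y'\ne b$. Choose $v\in\hat P_{y,t}$ with $v'=b-y'$. The tangent flow at the minimizer is a full plane, so $\hat\Gamma$ contains points $(y+rv+o(r),t-r^2)$ as $r\searrow0$. At these points the function is smaller by $r|b-y'|-o(r)$, a contradiction. Hence $y'=b$. Letting $\lambda\to\infty$, we find a point of $\hat\Gamma$ over $b$ at time $s$.

Thus, over $\{|y'|\le R\}\times[s_1,s_0]$, the set $\hat\Gamma\cap\mathcal Z$ is the graph $y''=u(t,y')$ of a function $u$. By \eqref{lagrange}, on every backward parabolic cylinder of radius $r$ the function $u$ differs by $O(r^{5/4})$ from its first-order spatial Taylor polynomial at the top center. Comparing these polynomials on overlapping cylinders shows that $u$ and $Du$ are H\"older continuous in $(t,y')$.

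\step{Step 3: The equation}
On the graph, the plane $S$ agrees $V_t\,\d t$-almost everywhere with $T_x\Gamma_t$, which is continuous in $(x,t)$. Let $u^l$ be a component of $u$, and let $v\in C^{1,2}$. Suppose that $u^l-v$ has a local maximum relative to $\{t\le s\}$ at a point $(s,b)$ with $s_1<s\le s_0$ and $|b|<R$. We may assume that the maximum is strict and equal to zero. Let $f:=y''_l-v(t,y')$, and let $\bx\in\Gamma$ be the corresponding point. We claim that $\Box f\ge0$ at $\bx$ for $S=T_x\Gamma_s$.

Suppose not. Extend $f$ as $\chi f-(1-\chi)$, where the cut-off $\chi$ equals $1$ near the point and has small support. The extension is negative on $\hat\Gamma\cap\{t\le s\}$, except at that point and its periodic copies. So, for small $c>0$, the function $f+c$ satisfies the hypotheses of Lemma~\ref{lem:maximum} on $[s_1,s]$. It follows that $\mu_t$ vanishes on a fixed neighborhood of $x$ for all $t<s$ close to $s$. Then $\Theta(\bx)=0$, which contradicts $\bx\in\Gamma$.

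Now $\dv_S\nabla\tilde f_t$ is the trace of the Hessian of $f_t$ over the tangent plane of the graph, both taken with respect to $g_t$. At a point where $Dv=Du^l$ we therefore have
\[
\Box f=-\partial_tv+h^{ij}\partial_{ij}v+b^l .
\]
Here $(h^{ij})$ is the inverse of the metric induced by $g_t$ on the graph, and $b^l$ collects the Christoffel terms. Both are smooth functions of $(y',u,Du)$, with all derivatives H\"older continuous in $t$. Arguing in the same way at minima, we see that $u^l$ is a viscosity solution of
\begin{equation}\label{graph_eq}
\partial_tu^l=h^{ij}\partial_{ij}u^l+b^l .
\end{equation}
We regard \eqref{graph_eq} as a linear, uniformly parabolic equation, whose coefficients are H\"older continuous by Step~2. By Schauder theory \cite[Chapters~IV and~V]{Lieberman}, it has a classical solution $v$, continuous up to the parabolic boundary and equal to $u^l$ there. For $\eps>0$, the functions $\pm(u^l-v)-\eps t$ cannot attain a maximum off the parabolic boundary. Hence $u^l=v$. Difference quotients and the interior Schauder estimates now give continuity of all spatial derivatives of $u$ and $\partial_tu$. Finally, \eqref{graph_eq} is \eqref{classical} for the defining function $y''-u$.
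\end{proof}

\subsection{Weak-strong uniqueness}
As in the deterministic theory \cite{AS}, the barrier is a squared distance.

\begin{proof}[Proof of Theorem~\ref{th:uniqueness}]
Let $\pi_t$ be the nearest point projection onto $\Phi_t^{-1}(M_t)$, defined on a tube whose width is uniform in $t\in[0,t_*]$. Put $F_t(y):=y-\pi_t(y)$. On $M_t$, the map $\tilde F_t$ vanishes and $\ker D\tilde F_t=T_xM_t$. For $x$ near $M_t$, with nearest point $\bar x$, and for any $S\in G$, we thus have
\[
|x-\bar x|\le C|\tilde F_t(x)|,\qquad|S-T_{\bar x}M_t|\le C\bigl(|D\tilde F_t(x)S|+|\tilde F_t(x)|\bigr).
\]
Together with \eqref{classical}, this gives $|\Box F|\le C(|\tilde F|+|D\tilde F\,S|)$. Hence, with the Frobenius norm,
\[
\Box|F|^2=2\tilde F\cdot\Box F-2|D\tilde F\,S|^2\le C|\tilde F|^2 .
\]
Truncate $|F|^2$ smoothly to a function $\psi$ that equals $|F|^2$ near $\Phi_t^{-1}(M_t)$, is positive elsewhere, and is constant outside the tube. Then $\Box\psi\le C\tilde\psi$ everywhere. Lemma~\ref{lem:maximum} applies on $[0,t_*]$ to $f:=e^{-(C+1)t}\psi-2c$ for every $c>0$. Letting $c\searrow0$, we obtain $\supp\mu_t\subset M_t$.

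By Lemma~\ref{lem:varifolds}~\eqref{constancy} and right-continuity, on each component of $M_t$ we have $\mu_t=\theta_t\,\cH^m$ for all $t<t_*$, where $\theta_t$ is integer-valued and c\`adl\`ag with $\theta_0=1$. By \eqref{brakke}, it can only jump downwards, so $\theta_t\le1$. On the other hand, $\Sigma_t$ is a cycle supported in $M_t$. By the constancy theorem for currents, it has a constant integer multiplicity on each component. This multiplicity is continuous in $t$, hence equal to $1$. Now \eqref{enhanced} gives $\theta_t=1$.
\end{proof}

\section{Concluding remarks}\label{sec:conclusion}
Theorem~\ref{th:regularity} gives smoothness on an open dense set without any hypothesis. As in Brakke's theorem, it gives smoothness almost everywhere when the multiplicity is one. We do not know whether the flows of Theorem~\ref{th:existence} keep unit multiplicity, or whether a sufficiently nondegenerate noise excludes unstable self-shrinkers as tangent flows.

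The solutions are weak in the probabilistic sense. It is open whether they can be chosen adapted to the filtration of the $\beta^k$ beyond the first singularity. We have also not identified the limits of the particular approximations in \cite{Yip,RW}. Theorems~\ref{th:monotonicity} and~\ref{th:regularity} apply to any limit that satisfies Definition~\ref{def:solution}.

Finally, the transport structure is essential. For a noise acting in the direction of the unit normal, as in \cite{HRR,DHR}, the stochastic step is not induced by diffeomorphisms, and the It\^o correction to the area contains curvature. Our arguments do not cover that model.

\appendix

\section{Integral varifolds with square-integrable mean curvature}\label{app:varifolds}
We use two classical theorems. By Allard's compactness theorem \cite[Theorem~6.4]{Allard}, a sequence of integral varifolds with locally bounded mass and first variation has a subsequence that converges to an integral varifold. By Brakke's perpendicularity theorem \cite[\S5.8]{Brakke}, the mean curvature of an integral varifold with locally bounded first variation is almost everywhere normal to it. The two lemmas below are stated on $\TT^d$. They hold in open subsets of $\R^d$, for compactly supported test functions, with the same proofs.

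\begin{lemma}\label{lem:varifolds}
\begin{enumerate}
\item\label{compact} The set $\cK_R:=\{\mu\in\cM:|\mu|+\cW(\mu)\le R\}$ is compact. On it, $\mu\mapsto V_\mu$ is continuous, and $\mu\mapsto\int\phi|H|^2\,\d\mu$ is lower semicontinuous for continuous $\phi\ge0$. In particular, all integrands in \eqref{brakke} are Borel functions of $\mu_s$.
\item\label{constancy} If $\cW(\mu)<\infty$ and $\mu$ is carried by a smooth connected $m$-dimensional submanifold $M$, then $\mu=\theta\,\cH^m\rest M$ with a constant integer $\theta\ge0$.
\item Let $f\ge0$ be a polynomial on $\R^d$ and $\rho=\rho(w,\sigma)$, where $w=x-z$ for a fixed $z$. If $\cW(\mu)<\infty$, then the periodic lift of $\mu$ satisfies Huisken's identity \cite{Huisken,Ecker}
\begin{equation}\label{huisken}
\cB(\mu,f\rho)-\mu(f\,\partial_\sigma\rho)=-\int\Bigl(f\Bigl|H+\frac{S^\perp w}{2\sigma}\Bigr|^2+\dv_S\nabla f\Bigr)\rho\,\d V_\mu .
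\end{equation}
The same holds for measures on $\R^d$ whose mass and $\int|H|^2$ on balls grow polynomially.
\end{enumerate}
\end{lemma}

\begin{proof}
On $\cK_R$ we have $\int|H|\,\d\mu\le R$. So every sequence $\mu_n\in\cK_R$ has a subsequence for which $V_{\mu_n}$ converges to an integral varifold. This varifold is determined by its weight $\mu$. By \eqref{first_var}, the measures $H_n\mu_n$ converge to the negative of its first variation. By lower semicontinuity of convex functionals of measures, the limit has the form $H\mu$ with $\int\phi|H|^2\,\d\mu\le\liminf\int\phi|H_n|^2\,\d\mu_n$. This proves the first statement.

For the second, \eqref{first_var} and perpendicularity give $\int_M\theta\dv_MY\,\d\cH^m=0$ for compactly supported tangent fields $Y$, where $\theta$ is the multiplicity. So $\theta$ is constant.

For the third, add to the left-hand side of \eqref{huisken} the vanishing quantity $\int(\dv_SY+H\cdot Y)\,\d V_\mu$ with $Y=f\nabla\rho-\rho\nabla f$. The result is
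\[
\int\bigl(-f\rho|H|^2+2fH\cdot\nabla\rho+f(\dv_S\nabla\rho-\partial_\sigma\rho)-\rho\dv_S\nabla f\bigr)\,\d V_\mu .
\]
Now use $\dv_S\nabla\rho-\partial_\sigma\rho=-|S^\perp\nabla\rho|^2/\rho$, $\nabla\rho=-\rho w/(2\sigma)$, and $H=S^\perp H$.
\end{proof}

\begin{lemma}\label{lem:in_measure}
Suppose that $\mu^n\to\mu$ in measure as maps $(0,T)\to\cM$, and that $\esssup_t|\mu^n_t|+\int_0^T\cW(\mu^n_t)\,\d t$ is bounded. Then $\int_0^T\cW(\mu_t)\,\d t\le\liminf_n\int_0^T\cW(\mu^n_t)\,\d t$, and $V_{\mu^n}(f)\to V_\mu(f)$ in $L^2(0,T)$ for continuous $f$. Moreover, for $0\le\phi\in C^2(\TT^d)$ and $0\le s\le t\le T$,
\[
\limsup_n\int_s^t\cB(\mu^n_{t'},\phi)\,\d t'\le\int_s^t\cB(\mu_{t'},\phi)\,\d t' .
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:varifolds}~\eqref{compact}, for $\eps>0$ the functional $\int(\phi+\eps)|H|^2\,\d\mu$, extended by $\infty$, is lower semicontinuous on all of $\cM$. Fatou's lemma gives the first claim. Letting $\eps\searrow0$, it also gives lower semicontinuity of $\int_s^t\int\phi|H|^2\,\d\mu^n_{t'}\,\d t'$.

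Outside a set of times of measure $C/R$, both $\mu^n_t$ and $\mu_t$ lie in $\cK_R$, where $\mu\mapsto V_\mu(f)$ is uniformly continuous. So $V_{\mu^n}(f)\to V_\mu(f)$ in measure, and by the mass bound also in $L^2(0,T)$. The last claim follows, since $\int H\cdot\nabla\phi\,\d\mu=-V_\mu(\dv_S\nabla\phi)$.
\end{proof}

\section{Random test functions}\label{app:product}

\begin{lemma}[product rule]\label{lem:product}
Let $\mu$ be a stochastic Brakke flow. Let $\phi\ge0$, $b$, and $(\sigma_k)_k$ be adapted processes whose paths are continuous in $H^\ell(\TT^d)$, $H^\ell(\TT^d)$, and $\ell^2(H^\ell(\TT^d))$, respectively, for every $\ell$. Assume $\d\phi=b\,\d t+\sum_k\sigma_k\,\d\beta^k$. Then
\begin{equation}\label{product}
\mu_t(\phi_t)-\int_0^t\Bigl(\cB(\mu_s,\phi_s)+V_s\Bigl(A\phi_s+b_s+\sum_kL_k\sigma_{k,s}\Bigr)\Bigr)\d s-\sum_k\int_0^tV_s(L_k\phi_s+\sigma_{k,s})\,\d\beta^k_s
\end{equation}
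is almost surely nonincreasing in $t$.
\end{lemma}

\begin{proof}
For a trigonometric polynomial $\varphi$, write the process \eqref{brakke} as $\mu_0(\varphi)-D_t(\varphi)$, choosing versions that are linear in $\varphi$. Almost surely, $D_t(\varphi)$ is c\`adl\`ag, and it is nondecreasing for all $\varphi\ge0$ with rational coefficients. By the Riesz representation theorem, $D_t(\varphi)=\int_{(0,t]\times\TT^d}\varphi\,\d D$ for a locally finite random measure $D\ge0$.

Suppose first that $\phi$ takes values in a finite-dimensional space of trigonometric polynomials, with no sign condition. Its coefficients are continuous semimartingales, so they have no covariation with $D$. The scalar product rule then shows that \eqref{product} equals
\[
\mu_0(\phi_0)-\int_{(0,t]\times\TT^d}\phi_s(x)\,\d D(s,x).
\]
In the general case, apply this to the Fourier truncations of $\phi$. The truncations of $\phi$, $b$, and $(\sigma_k)_k$ converge locally uniformly in time in $C^2$, $C^2$, and $\ell^2(C^2)$. By \eqref{cond_xi} and \eqref{moments}, every term converges locally uniformly in probability. So the identity holds for $\phi$, and the claim follows from $\phi\ge0$.
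\end{proof}

\end{document}
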